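\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,bbm,fullpage}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{example}{Example}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb R}
\newcommand{\N}{\mathbb N}
\newcommand{\PP}{\mathbb P}
\newcommand{\EE}{\mathbb E}
\newcommand{\UU}{\mathbbm 1}
\newcommand{\BB}{\mathcal B}
\newcommand{\FF}{\mathcal F}
\newcommand{\Av}{\mathsf A}
\newcommand{\dd}{\,\mathrm d}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title[Almost sure limit theorems without mixing]{Almost sure limit theorems without mixing, with applications to continued fractions, inner functions and geodesic flows}
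\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For a conservative ergodic transformation $T$ preserving an infinite measure $\mu$, Birkhoff's theorem fails under every normalisation. Its almost sure substitutes have been proved under mixing or other quantitative hypotheses. We show that pointwise dual ergodicity alone gives both a pointwise ergodic theorem and an exact law of the iterated logarithm. If $(a_n)$ is the return sequence and $f\ge0$ is integrable, then almost everywhere
\[
\lim_{N\to\infty}\frac1{\log a_N}\sum_{k=1}^N\frac{f\circ T^k}{a_k}=\int f\dd\mu=\limsup_{N\to\infty}\frac{1}{B(N)}\sum_{k=1}^Nf\circ T^k,
\]
where $B$ is given explicitly in terms of $(a_n)$. Regular variation is not assumed. An integral test determines the upper limit for every other increasing normalisation, and the results extend to non-integrable observables. Both theorems fail under weak pointwise dual ergodicity. We also answer an open question by constructing a pointwise dual ergodic transformation with no Darling--Kac set. The applications include the geodesic flow of every recurrent oriented hyperbolic manifold of infinite volume.
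\end{abstract}

\subjclass[2020]{37A40, 37A50, 60F15, 37D40, 11K50}
\keywords{Infinite ergodic theory; pointwise dual ergodicity; second order ergodic theorem; law of the iterated logarithm; Darling--Kac sets}

\maketitle

\section{Introduction}

Given a conservative ergodic transformation $T$ which preserves a $\sigma$-finite measure $\mu$, we are interested in the growth along typical orbits of the \emph{Birkhoff sums}
\[
S_Nf:=\sum_{k=0}^{N-1}f\circ T^k .
\]
Birkhoff's theorem settles the matter when $\mu$ is finite and $f$ is integrable. If $f>0$ and exactly one of these two conditions fails, then by Aaronson's theorems \cite[\S\S2.3--2.4]{Aa} there is no sequence $(d_N)$ with $S_Nf/d_N\to1$ almost everywhere (a.e.). One would like to know what can still be said almost surely, and for which systems.

One approach is to modify the sums. For finite measures one removes the largest terms, see \cite{DV,AN,KS} and, for recent developments, \cite{AL,CS}. For infinite measures Bonanno and Schindler \cite{BS1} prolong the sum by the length of the longest excursion. In \cite{BS2} they combine the two operations to treat non-integrable observables. Their laws for prolonged sums require a $\psi$-mixing induced process and a slowly varying wandering rate, and in \cite{BS1} they ask how far these restrictions can be relaxed.

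Probability theory suggests two results which leave the orbit intact. The first is the theorem of Chung and Erd\H os \cite{CE} on logarithmically weighted occupation times. Aaronson, Denker and Fisher \cite{ADF} proved this \emph{second order ergodic theorem} for certain pointwise dual ergodic transformations, subject to an additional quantitative hypothesis. The second is the law of the iterated logarithm for occupation times. It goes back to Chung and Hunt \cite{CH} and Erd\H os and Taylor \cite{ET}, and was extended to renewal processes in \cite{FP,JP} and to Harris chains in \cite{Ch}. For transformations whose return sequence varies regularly with index in $(0,1)$, Aaronson and Denker \cite{AD} proved the exact law under $\psi$-mixing. Aaronson and Zweim\"uller \cite[Theorem 2.3]{AZ} weakened this to $\psi^*$-mixing together with a rate of reverse $\phi$-mixing. By contrast, the Darling--Kac theorem on convergence in distribution needs no mixing at all: pointwise dual ergodicity and regular variation suffice \cite[\S3.7]{Aa}.

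In this paper we prove both almost sure laws for \emph{every} pointwise dual ergodic transformation, whatever its return sequence. We also compute $\limsup_N S_Nf/b(N)$ for every increasing normalisation $b$. The theorems allow time to be measured by the Birkhoff sums of a non-integrable observable, so they cover both of Aaronson's situations as well as that of \cite{BS2}. They do not contain the trimmed laws, but they give the limit in \cite{BS2} without trimming, outside a set of times of logarithmic density zero.

Two examples delimit the hypothesis. Both laws fail for the weakly pointwise dual ergodic transformations of \cite{AZ}, although the Darling--Kac theorem holds for these. In the other direction, we construct a pointwise dual ergodic transformation with no Darling--Kac set. Whether one exists is recorded as an open question in \cite{AZ,MT,KT}.

The proofs replace mixing by stationarity. Pointwise dual ergodicity gives uniform information only on a set of good points, and an orbit may leave this set for a long time. For the second order theorem we show that an average over scales at one point can be exchanged for an average along the orbit, in which the bad points are negligible. For the law of the iterated logarithm we use a square function estimate to select scales at which a long run of bad points is even less likely than the rare event we are looking for.

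Section \ref{sec:setting} fixes the notation. Section \ref{sec:results} contains the theorems and their applications. The general results are proved in Section \ref{sec:proofs}, and the applications in Section \ref{sec:appl}.

\section{The setting}\label{sec:setting}

Throughout, $(X,\BB,\mu)$ is a standard $\sigma$-finite measure space and $T$ is conservative, ergodic and measure-preserving. The \emph{transfer operator} is defined by $\int \widehat Tf\cdot h\dd\mu=\int f\cdot h\circ T\dd\mu$. It is given by a Markov kernel, and we always use the versions of functions which this kernel provides. The ratio theorems of Hopf and Hurewicz \cite[\S2.2]{Aa} state that, for $f,h\in L^1(\mu)$ with $h\geq 0$ and $\int h\dd\mu>0$, both $S_nf/S_nh$ and $\sum_{k<n}\widehat T^kf/\sum_{k<n}\widehat T^kh$ tend a.e.\ to $\int f\dd\mu/\int h\dd\mu$.

The map $T$ is \emph{pointwise dual ergodic}, with \emph{return sequence} $(a_n)$, if
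\begin{equation}\label{pde}
\frac1{a_n}\sum_{k=0}^{n-1}\widehat T^kf\longrightarrow\int f\dd\mu\quad\text{a.e., for all non-negative }f\in L^1(\mu).
\end{equation}
It is \emph{weakly pointwise dual ergodic} if \eqref{pde} holds in measure on sets of finite measure, and holds a.e.\ with $\limsup$ in place of the limit. A set $A$ with $0<\mu(A)<\infty$ is a \emph{Darling--Kac set} if the convergence for $f=\UU_A$ is essentially uniform on $A$.

To include non-integrable observables, fix a measurable $g:X\to[0,\infty)$ with $\int g\dd\mu=\infty$ and regard $S_kg$ as the time elapsed after $k$ steps. The sums up to time $t$ and their duals are
\[
\Sigma_tf:=\sum_{k\ge0}\UU_{\{S_kg<t\}}\,f\circ T^k,\qquad
\widehat\Sigma_tf:=\sum_{k\ge0}\widehat T^k\big(\UU_{\{S_kg<t\}}f\big).
\]

\begin{definition}\label{def:pair}
Let $a:[0,\infty)\to(0,\infty)$ be continuous and strictly increasing. The pair $(T,g)$ is \emph{pointwise dual ergodic with return function $a$} if there is a set $F$ with $0<\mu(F)<\infty$ such that, for every measurable $A\subset F$,
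\[
\lim_{t\to\infty}\widehat\Sigma_t\UU_A/a(t)=\mu(A)\quad\text{a.e.\ on }F.
\]
\end{definition}

The principal case is $\mu(X)=\infty$ and $g\equiv1$, where $\Sigma_Nf=S_Nf$. Here \eqref{pde} implies Definition \ref{def:pair} with $a(n)\sim a_n$. Indeed, the dual sums of an indicator diverge and have increments at most $1$, so they are asymptotic to a continuous strictly increasing function.

We shall see that a return function satisfies $a(t)\to\infty$ and $a(t)=o(t)$. We put
\begin{equation}\label{def:UB}
U(\lambda):=\lambda\int_0^\infty e^{-\lambda t}a(t)\dd t,\qquad L(t):=\log\log a(t),\qquad B(t):=\inf_{\lambda>0}\big(\lambda t+L(t)\big)U(\lambda),
\end{equation}
the last two for large $t$, and
\[
I(m,t):=\sup_{\lambda>0}\Big(\frac m{U(\lambda)}-\lambda t\Big).
\]

Finally we recall inducing. For a set $E$ with $\mu(E)=1$, let $\varphi_E$ be the first return time, $T_E=T^{\varphi_E}$ the induced map and $P$ its transfer operator. The map $T_E$ is ergodic and preserves $\mu|_E$. On $E$ we set
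\[
Y:=S_{\varphi_E}g,\qquad \tau_m:=\sum_{i=0}^{m-1}Y\circ T_E^i,\qquad C_t:=\#\{m\ge0:\tau_m<t\}=\Sigma_t\UU_E .
\]
Kac's formula gives $\int_EY\dd\mu=\infty$, so $\tau_m/m\to\infty$ a.e. For $h$ supported on $E$, duality gives
\begin{equation}\label{induced}
\widehat\Sigma_th=\sum_{m\ge0}P^m\big(\UU_{\{\tau_m<t\}}h\big)\quad\text{on }E.
\end{equation}
We write $\Av_nh:=\frac1n\sum_{i<n}h\circ T_E^i$. The symbols $\sim$ and $\asymp$ mean that a ratio tends to $1$, respectively stays between two positive constants. For regular variation see \cite{BGT}.

\section{The main results}\label{sec:results}

The first theorem is a pointwise ergodic theorem. Let $M_\alpha$ have the normalised Mittag-Leffler law of order $\alpha$. Thus $M_0$ is exponential with mean $1$ and $M_1=1$. For $0<\alpha<1$ we have $M_\alpha=\Gamma(1+\alpha)Z^{-\alpha}$, where $\EE e^{-\lambda Z}=e^{-\lambda^\alpha}$.

\begin{theorem}\label{thm:second}
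Let $(T,g)$ be pointwise dual ergodic with return function $a$, and let $f\in L^1(\mu)$. Then
\begin{equation}\label{CE}
\lim_{N\to\infty}\frac1{\log a(S_Ng)}\sum_{k=0}^{N-1}\frac{f\circ T^k}{a(S_kg)}=\int f\dd\mu\quad\text{a.e.}
\end{equation}
Moreover, for every sequence $(t_j)$ with $\liminf_j a(t_{j+1})/a(t_j)>1$,
\begin{equation}\label{lac}
\lim_{J\to\infty}\frac1J\sum_{j=1}^J\frac{\Sigma_{t_j}f}{a(t_j)}=\int f\dd\mu\quad\text{a.e.}
\end{equation}
If $a$ is regularly varying with index $\alpha\in[0,1]$, then for a.e.\ $x$ the empirical distribution of the numbers $\Sigma_{t_j}f(x)/a(t_j)$, $j\le J$, converges weakly to the law of $M_\alpha\int f\dd\mu$.
\end{theorem}

The last assertion is an almost sure Darling--Kac theorem; see \cite{CG} for almost sure versions of other limit theorems in dynamics. For $g\equiv1$ and $\alpha>0$, taking $t_j=\theta^j$ in \eqref{lac} and letting $\theta\downarrow1$ gives the other average considered in \cite{ADF}:
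\[
\frac1{\log N}\sum_{n=1}^N\frac{S_nf}{n\,a(n)}\longrightarrow\int f\dd\mu\quad\text{a.e.}
\]

The second theorem gives the exact size of the largest values of the sums.

\begin{theorem}\label{thm:lil}
Let $(T,g)$ be pointwise dual ergodic with return function $a$. For every non-negative $f\in L^1(\mu)$,
\begin{equation}\label{LIL}
\limsup_{N\to\infty}\frac{S_Nf}{B(S_Ng)}=\int f\dd\mu\quad\text{a.e.}
\end{equation}
If $a$ is regularly varying with index $\alpha\in[0,1]$, then, with $0^0=1$,
\begin{equation}\label{Brv}
B(t)\sim K_\alpha\,L(t)\,a\Big(\frac t{L(t)}\Big),\qquad K_\alpha:=\frac{\Gamma(1+\alpha)}{\alpha^\alpha(1-\alpha)^{1-\alpha}} .
\end{equation}
\end{theorem}

This is one instance of a formula which holds for all normalisations.

\begin{theorem}\label{thm:test}
Let $(T,g)$ be pointwise dual ergodic, and let $b:[0,\infty)\to(0,\infty)$ be continuous, strictly increasing and unbounded. With $\inf\emptyset=\infty$, put
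\[
c(b):=\inf\Big\{c>0:\int_0^\infty e^{-I(c\,b(t),\,t)}\dd\log b(t)<\infty\Big\}.
\]
Then, for every non-negative $f\in L^1(\mu)$ with positive integral,
\[
\limsup_{N\to\infty}\frac{S_Nf}{b(S_Ng)}=c(b)\int f\dd\mu\quad\text{a.e.}
\]
\end{theorem}

\begin{remark}
For $a(t)\sim\sqrt{2t/\pi}$ and $a(t)\sim\pi^{-1}\log t$, formula \eqref{Brv} gives the functions $\sqrt{2t\log\log t}$ of \cite{CH} and $\pi^{-1}\log t\,\log\log\log t$ of \cite{ET}. If $\mu$ is a probability measure and $\alpha>0$, the choice $f\equiv1$ turns \eqref{LIL} into
\[
\liminf_{N\to\infty}\frac{S_Ng}{a^{-1}(N/\log\log N)\,\log\log N}=K_\alpha^{-1/\alpha}\quad\text{a.e.}
\]
For $\alpha<1$ this is the law proved under mixing in \cite{AD,AZ}.
\end{remark}

When both the measure and the integral of $g$ are infinite, we can compare two ways of measuring time. Recall that $D\subset\N$ has \emph{logarithmic density zero} if $\sum_{n\in D,\,n\le N}1/n=o(\log N)$.

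\begin{corollary}\label{cor:density}
Let $\mu(X)=\infty$, and let $(T,1)$ and $(T,g)$ be pointwise dual ergodic with return functions $a_1$ and $a_g$. Suppose that $a_1$ is regularly varying with index $1$ and that $a_1(t)/a_g(t)\to\gamma\in(0,\infty)$. Then, for a.e.\ $x$ and every $\eps>0$, the set $\{N:|S_Ng(x)/N-\gamma|>\eps\}$ has logarithmic density zero.
\end{corollary}

\subsection{Statements on the role of the assumption}

A set with a continued fraction mixing return time process is a Darling--Kac set \cite[Lemma 3.7.4]{Aa}. Part (i) below therefore shows that our theorems reach transformations which have no such set. Part (ii) shows that the almost everywhere convergence in \eqref{pde} is needed.

\begin{theorem}\label{thm:examples}
There are conservative ergodic transformations preserving an infinite measure, with return sequence $a_n\sim2\sqrt{n/\pi}$, of each of the following kinds.
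\begin{itemize}
\item[(i)] $T$ is pointwise dual ergodic and has no Darling--Kac set.
\item[(ii)] $T$ is weakly pointwise dual ergodic, and for some set $E$ with $\mu(E)=1$ we have a.e.
\[
\liminf_{N\to\infty}\frac1{\log a_N}\sum_{k=1}^N\frac{\UU_E\circ T^k}{a_k}=0,\qquad\lim_{N\to\infty}\frac{S_N\UU_E}{B(N)}=0 .
\]
\end{itemize}
\end{theorem}

\subsection{Applications}

\begin{example}[Non-regular continued fractions]
We begin with the two algorithms studied in \cite{BS2}. Their induced maps are mixing, and they serve to illustrate Corollary \ref{cor:density}. Write the backward and the even-integer expansions of an irrational $x\in(0,1)$ as
\[
x=1-\cfrac1{d_1-\cfrac1{d_2-\dotsb}}=\cfrac1{2h_1\pm\cfrac1{2h_2\pm\dotsb}},\qquad d_j\ge2,\quad h_j\ge1 .
\]

\begin{theorem}\label{thm:cf}
For a.e.\ $x$ and every $\eps>0$, both inequalities
\[
\Big|\frac1N\sum_{j=1}^Nd_j(x)-3\Big|\le\eps,\qquad\Big|\frac1N\sum_{j=1}^N2h_j(x)-4\Big|\le\eps
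\]
hold for all $N$ outside a set of logarithmic density zero.
\end{theorem}

The first average converges in measure \cite{Aa86} and diverges a.e.\ \cite{AN}. For the second, the arXiv version of \cite{BS2} states the constant $3$. The tails computed in Section \ref{sec:appl} give $\kappa=2$ rather than $\kappa=1$ in the notation of that paper, and hence the value $4$.
\end{example}

\begin{example}[Inner functions]
Let $\nu\neq0$ be a finite singular measure on $\R$, let $\beta\in\R$, and set
\[
T(z)=z+\beta+\int_\R\frac{1+sz}{s-z}\dd\nu(s),\qquad a_n=\frac1\pi\sum_{k=0}^{n-1}\operatorname{Im}\frac{-1}{T^k(i)} .
\]
The boundary map of $T$ preserves Lebesgue measure on $\R$. It is conservative exactly when $a_n\to\infty$, and it is then ergodic and pointwise dual ergodic with return sequence $(a_n)$ \cite[Chapter 6]{Aa}. Thus Theorems \ref{thm:second}--\ref{thm:test} apply, with $g\equiv1$, to every conservative map of this form. No regularity of $\nu$ is required, and all normalisations are read off from the orbit of the single point $i$.
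\end{example}

\begin{example}[Geodesic flows]
Let $\mathcal M=\Gamma\backslash\mathbb H^{d+1}$ be a complete oriented hyperbolic manifold of infinite volume. Denote its geodesic flow by $(\mathsf g_t)$, and normalise the Liouville measure $\mathsf m$ so that it projects to the volume. Fix $o\in\mathbb H^{d+1}$ and put
\begin{equation}\label{poincare}
a(t):=c_d\sum_{\gamma\in\Gamma:\ \dist(o,\gamma o)\le t}e^{-d\dist(o,\gamma o)},\qquad c_d:=\frac{2^d}{\operatorname{vol}(\mathbb S^d)} .
\end{equation}
By the Hopf--Tsuji--Sullivan theorem \cite{Su,Ni}, the flow is conservative and ergodic if and only if $a(t)\to\infty$. Rational ergodicity of such flows is studied in \cite{AS,Ro}. We obtain the almost sure rate of recurrence with no further assumption on the geometry.

\begin{theorem}\label{thm:geo}
Suppose that $a(t)\to\infty$, and define $B$ by \eqref{def:UB}. For every non-negative $f\in L^1(\mathsf m)$ and a.e.\ unit tangent vector $v$,
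\[
\lim_{t\to\infty}\frac1{\log a(t)}\int_0^t\frac{f(\mathsf g_sv)}{a(s)}\dd s=\int f\dd\mathsf m=\limsup_{t\to\infty}\frac1{B(t)}\int_0^tf(\mathsf g_sv)\dd s .
\]
\end{theorem}
\end{example}

\section{Proofs of the general results}\label{sec:proofs}

Until Subsection \ref{sub:examples}, the pair $(T,g)$ is pointwise dual ergodic. By Egorov's theorem there is a set $E\subset F$ of positive measure such that
\begin{equation}\label{uniform}
\widehat\Sigma_t\UU_F/a(t)\to\mu(F)\quad\text{uniformly on }E .
\end{equation}
The statements are unchanged if we multiply $\mu$ and divide $a$ by the same constant, so we assume $\mu(E)=1$. Norms, and integrals of functions defined on $E$, refer to $\mu|_E$. Put
\[
V_t:=\widehat\Sigma_t\UU_E|_E,\qquad\Phi(\lambda):=\int_E(1-e^{-\lambda Y})\dd\mu .
\]
The function $\Phi$ is concave, increasing and smaller than $1$, and $\Phi(\lambda)/\lambda\to\infty$ as $\lambda\to0$.

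The first lemma adapts the R\'enyi inequality and the asymptotic renewal equation of \cite[\S\S3.7--3.8]{Aa} to our setting.

\begin{lemma}\label{lem:basic}
As $t\to\infty$ and $\lambda\to0$:
\begin{itemize}
\item[(i)] $\|V_t\|_\infty=O(a(t))$, $\int C_t\dd\mu\sim a(t)$ and $\int C_t^2\dd\mu=O(a(t)^2)$;
\item[(ii)] $a(t)\to\infty$ and $a(t)=o(t)$;
\item[(iii)] $\Phi(\lambda)U(\lambda)\to1$ and $a(t)\asymp1/\Phi(1/t)$.
\end{itemize}
\end{lemma}

\begin{proof}
(i) The bound on $V_t$ follows from \eqref{uniform}. Bounded convergence gives $\int C_t=\int V_t\sim a(t)$. Since $C_t^2\le2\sum_m\UU_{\{\tau_m<t\}}C_t\circ T_E^m$, we have $\int C_t^2\le2\int V_tC_t=O(a(t)^2)$.

(ii) As $C_t\uparrow\infty$, we have $a(t)\to\infty$. Also $C_t/t\to0$ a.e. If $a(t)\ge\eps t$ along a sequence, then $C_t/a(t)\to0$ a.e.\ along it, and hence in $L^1$ by the $L^2$ bound. This contradicts (i).

(iii) Let $R_\lambda:=\lambda\int_0^\infty e^{-\lambda t}\widehat\Sigma_t\UU_F\dd t=\sum_k\widehat T^k(e^{-\lambda S_kg}\UU_F)$. By \eqref{uniform}, $R_\lambda/U(\lambda)\to\mu(F)$ uniformly on $E$. If $h\ge0$ denotes the first hitting time of $E$, telescoping gives
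\[
\int_E(1-e^{-\lambda Y})R_\lambda\dd\mu=\int_F\sum_{k:\,T^kx\in E}e^{-\lambda S_kg(x)}\big(1-e^{-\lambda Y(T^kx)}\big)\dd\mu(x)=\int_Fe^{-\lambda S_hg}\dd\mu .
\]
The right side tends to $\mu(F)$, so $\Phi U\to1$. Monotonicity of $a$ gives $a(t)\le e\,U(1/t)$. Conversely, subadditivity of $1-e^{-s}$ gives $\mu(\tau_m\ge t)\le2m\Phi(1/t)$. Summing $\mu(\tau_m<t)$ over $m\le1/(4\Phi(1/t))$, we get $\int C_t\ge1/(8\Phi(1/t))$.
\end{proof}

Let $P_\lambda h:=P(e^{-\lambda Y}h)$, so that $P_\lambda^m1=P^m(e^{-\lambda\tau_m})$. Its value at $x$ is the Laplace transform of the conditional law of $\tau_m$, given that the $m$-th iterate equals $x$. Put $r_\lambda:=\sum_{m\ge0}P_\lambda^m1$. Taking Laplace transforms in \eqref{induced}, and using Definition \ref{def:pair} and Lemma \ref{lem:basic}, we obtain
\begin{equation}\label{abel}
C_0:=\sup_{\lambda\le1}\|\Phi(\lambda)r_\lambda\|_\infty<\infty,\qquad\lim_{\lambda\to0}\Phi(\lambda)\sum_{m\ge0}P_\lambda^m\UU_A=\mu(A)\quad\text{a.e.\ on }E
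\end{equation}
for every measurable $A\subset E$. This yields a conditional Darling--Kac theorem which needs no regular variation.

\begin{lemma}\label{lem:quenched}
For a.e.\ $x\in E$,
\[
\lim_{m\to\infty}\ \sup_{\lambda>0}\big|P_\lambda^m1(x)-e^{-m\Phi(\lambda)}\big|=0.
\]
\end{lemma}

\begin{proof}
Write $\Phi=\Phi(\lambda)$, $h=\Phi r_\lambda$ and $e_\lambda=|h-1|+\Phi\sum_mP_\lambda^m|h-1|$. By \eqref{abel} and Egorov's theorem, $h\to1$ uniformly outside a set $A$ of arbitrarily small measure. Applying \eqref{abel} to $A$ gives $\limsup_{\lambda\to0}e_\lambda\le(C_0+1)\mu(A)$ a.e. Hence $e_\lambda\to0$ a.e. Fix a point $x$ where this holds.

Let $H_m=P_\lambda^mh(x)$ and $k_m=P_\lambda^m1(x)$. Since $P_\lambda h=h-\Phi$,
\[
H_{m+1}=H_m-\Phi k_m=(1-\Phi)H_m+\Phi P_\lambda^m(h-1)(x).
\]
Iterating gives $|H_m-(1-\Phi)^m|\le e_\lambda(x)$. Therefore $\delta_\lambda:=\sup_m|H_m-e^{-m\Phi}|\to0$ as $\lambda\to0$.

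Given $\eps>0$, let $n=\lceil\eps/\Phi\rceil$. The mean of $k_m,\dots,k_{m+n-1}$ is $(H_m-H_{m+n})/(n\Phi)$, which is within $2\delta_\lambda/\eps$ of the interval $[e^{-(m+n)\Phi},e^{-m\Phi}]$. As $(k_m)$ is non-increasing and bounded by $1$,
\[
e^{-(m+n)\Phi}-2\delta_\lambda/\eps\le k_m\le e^{-(m-n)^+\Phi}+2\delta_\lambda/\eps .
\]
It follows that $\sup_m|k_m-e^{-m\Phi}|\to0$ as $\lambda\to0$. Choose $\lambda_0$ so that this supremum is at most $\eps$ for $\lambda\le\lambda_0$. For $\lambda>\lambda_0$, monotonicity in $\lambda$ bounds both $k_m$ and $e^{-m\Phi}$ by $\eps+e^{-m\Phi(\lambda_0)}$. The lemma follows.
\end{proof}

\subsection{Proofs of Theorem \ref{thm:second} and Corollary \ref{cor:density}}

The next proposition exchanges an average over scales for averages along the orbit. A principle of this kind is familiar from tangent measure distributions \cite{MP}.

\begin{proposition}\label{prop:scales}
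Let $u\in(0,\infty]$ and $\chi(s)=\min\{s,u\}$, and put
\[
\psi_t:=\int_0^uP^{\lfloor sa(t)\rfloor}\UU_{\{\tau_{\lfloor sa(t)\rfloor}<t\}}\dd s .
\]
Suppose that $\psi_t$ tends a.e.\ on $E$ to a constant $\kappa$. Then, for $(t_j)$ as in Theorem \ref{thm:second},
\[
\frac1J\sum_{j=1}^J\chi\big(C_{t_j}/a(t_j)\big)\to\kappa\quad\text{a.e.\ on }E .
\]
\end{proposition}

\begin{proof}
In this proof write $a_j=a(t_j)$. Discarding finitely many terms, we assume $a_j\ge1$ and $a_{j+1}\ge\theta a_j$ for some $\theta>1$. Set
\[
\ell_j=\lceil j^2a_j\rceil,\qquad n_j=\lceil j^{10}a_j\rceil,\qquad c_{j,m}=\chi\big((m+1)/a_j\big)-\chi(m/a_j)\in[0,1/a_j].
\]
Since $C_t>m$ exactly when $\tau_m<t$,
\begin{equation}\label{twosums}
\chi(C_{t_j}/a_j)=\sum_{m\ge0}c_{j,m}\UU_{\{\tau_m<t_j\}},\qquad\psi_{t_j}=\sum_{m\ge0}c_{j,m}P^m\UU_{\{\tau_m<t_j\}} .
\end{equation}
In either sum, the terms with $m\ge\ell_j$ have total integral at most
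\begin{equation}\label{tail}
a_j^{-1}\int(C_{t_j}-\ell_j)^+\le(a_j\ell_j)^{-1}\int C_{t_j}^2=O(j^{-2}).
\end{equation}
It therefore suffices to prove the assertion for the truncated sums $\zeta_j:=\chi(\min\{C_{t_j},\ell_j\}/a_j)$. They satisfy $\|\zeta_j\|_2=O(1)$ and $0\le\zeta_j\le\ell_j/a_j=O(j^2)$.

\emph{Step 1: $\Av_{n_j}\zeta_j\to\kappa$ a.e.} Let
\[
D_j:=\zeta_j-\sum_{m<\ell_j}c_{j,m}\big(P^m\UU_{\{\tau_m<t_j\}}\big)\circ T_E^m .
\]
Then $P^{\ell_j}D_j=0$, so $D_j$ is orthogonal to $D_j\circ T_E^i$ for $i\ge\ell_j$. As $|D_j|\le\ell_j/a_j$, we get
\[
\|\Av_{n_j}D_j\|_2^2\le\frac{2\ell_j}{n_j}\Big(\frac{\ell_j}{a_j}\Big)^2=O(j^{-4}).
\]
Removing the compositions with $T_E^m$ from $D_j$ changes $\Av_{n_j}D_j$ by at most $\ell_j^2/(a_jn_j)=O(j^{-6})$. Together with \eqref{tail}, this gives $\|\Av_{n_j}(\zeta_j-\psi_{t_j})\|_1=O(j^{-2})$. Hence $\Av_{n_j}(\zeta_j-\psi_{t_j})\to0$ a.e.

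We conclude by Maker's argument \cite{Ma}. The functions $\psi_{t_j}\le V_{t_j}/a_j$ are uniformly bounded. With $\Delta_k=\sup_{j\ge k}|\psi_{t_j}-\kappa|$, Birkhoff's theorem gives $\limsup_j|\Av_{n_j}\psi_{t_j}-\kappa|\le\int\Delta_k$ a.e., and $\int\Delta_k\to0$.

\emph{Step 2: the functions $X_j:=\zeta_j-\Av_{n_j}\zeta_j$ are almost orthogonal.} We have $C_t\circ T_E^i\ge C_t-i$, and so $\zeta_k\circ T_E^i\ge\zeta_k-i/a_k$. The functions $\zeta_k\circ T_E^i$ and $\zeta_k$ have the same integral. Therefore
\[
\|\zeta_k\circ T_E^i-\zeta_k\|_1\le2i/a_k,\qquad\|X_k\circ T_E^i-X_k\|_1\le4i/a_k .
\]
For $j<k$, invariance of the measure now gives
\[
|\langle X_j,X_k\rangle|=\Big|\frac1{n_j}\sum_{i<n_j}\big\langle\zeta_j\circ T_E^i,\ X_k\circ T_E^i-X_k\big\rangle\Big|\le\|\zeta_j\|_\infty\frac{4n_j}{a_k}=O(j^{12}\theta^{j-k}).
\]
Since also $\|X_j\|_2=O(1)$, we obtain $\|\sum_{j\le J}X_j\|_2^2=O(J\log J)$.

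By the Borel--Cantelli lemma, $J^{-1}\sum_{j\le J}X_j\to0$ a.e.\ as $J$ runs through the squares. By Step 1, $J^{-1}\sum_{j\le J}\zeta_j\to\kappa$ a.e.\ along the squares. As $\zeta_j\ge0$, the convergence holds along all integers.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:second}]
We first reduce to $C_t$. Let $y=T^hx$ be the first point of the orbit of $x$ in $E$, and let $s=S_hg(x)$. Then $\Sigma_t\UU_E(x)=C_{t-s}(y)$. If $t-s\le\tau_m(y)\le\tau_{m'}(y)<t$ with $m\le m'$, the values $\min\{Y(T_E^iy),1\}$ for $m\le i<m'$ add up to at most $s$. Birkhoff's theorem then gives $m'-m=o(m')$. Thus $C_{t-s}(y)\sim C_t(y)$, and by Hopf's theorem
\begin{equation}\label{reduce}
\Sigma_tf(x)=\Big(\int f\dd\mu+o(1)\Big)C_t(y)\quad\text{for a.e.\ }x\in X .
\end{equation}
For $u=\infty$, formula \eqref{twosums} reads $\psi_t=V_t/a(t)$, which tends to $1$ a.e. So \eqref{lac} follows from Proposition \ref{prop:scales} and \eqref{reduce}.

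For \eqref{CE} we may assume $f\ge0$. Fix $\theta>1$ and define $t_j$, for large $j$, by $a(t_j)=\theta^j$. Let $W_J$ be the sum of $f\circ T^k/a(S_kg)$ over all $k$ with $S_kg<t_J$. Up to a term independent of $J$, it lies between $W_J'$ and $\theta W_J'$, where
\[
W'_J:=\sum_{j\le J}\theta^{-j}\big(\Sigma_{t_j}f-\Sigma_{t_{j-1}}f\big)=(1-\theta^{-1})J\int f\dd\mu+o(J)
\]
by partial summation and \eqref{lac}. If $t_J\le S_Ng<t_{J+1}$, the sum in \eqref{CE} lies between $W_J$ and $W_{J+1}$, while $\log a(S_Ng)\sim J\log\theta$. Letting $\theta\downarrow1$ along a sequence proves \eqref{CE}.

Finally, let $a$ be regularly varying with index $\alpha$. Then $U(1/t)\sim\Gamma(1+\alpha)a(t)$ by Karamata's theorem. For $s,\lambda>0$ and $m=\lfloor sa(t)\rfloor$ we get $m\Phi(\lambda/t)\to s\lambda^\alpha/\Gamma(1+\alpha)$. At a.e.\ $x$, Lemma \ref{lem:quenched} gives
\[
P^m(e^{-\lambda\tau_m/t})(x)\to\exp\big(-s\lambda^\alpha/\Gamma(1+\alpha)\big)\quad\text{for all }s,\lambda>0 .
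\]
By the continuity theorem for Laplace transforms, $P^m\UU_{\{\tau_m<t\}}(x)\to\PP(M_\alpha>s)$, except possibly when $\alpha=s=1$. (For $\alpha=0$ the limit measure is the mass $e^{-s}$ at the origin.) Hence $\psi_t\to\EE\min\{M_\alpha,u\}$ for finite $u$. The integrals of $\min\{\cdot,u\}$, for rational $u>0$, determine weak convergence to a probability measure on $[0,\infty)$. Proposition \ref{prop:scales} and \eqref{reduce} complete the proof.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:density}]
Fix $f\ge0$ with $\int f\dd\mu=1$, and let $0<\eps<\gamma$. Apply the last part of Theorem \ref{thm:second} to both pairs, with $t_j=\theta^j$. As $M_1=1$, at a.e.\ point both $S_{\lceil\theta^j\rceil}f/a_1(\theta^j)$ and $\Sigma_{\theta^j}f/a_g(\theta^j)$ tend to $1$ along a set of $j$ of density one. We also have $a_g((\gamma\pm\eps)N)\sim(1\pm\eps/\gamma)a_1(N)$. If $\theta$ is close enough to $1$, monotonicity therefore gives
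\[
\Sigma_{(\gamma-\eps)N}f<S_Nf<\Sigma_{(\gamma+\eps)N}f
\]
for all $N$ outside a set of logarithmic density zero. The first inequality forces $S_Ng\ge(\gamma-\eps)N$, and the second forces $S_Ng<(\gamma+\eps)N$.
\end{proof}

\subsection{Proof of Theorem \ref{thm:test}}

Let $\Lambda:=\limsup_NS_N\UU_E/b(S_Ng)$. By Hopf's theorem it suffices to show that $\Lambda=c(b)$ a.e. Since $S_Ng\circ T\le S_{N+1}g$, we have $\Lambda\circ T\ge\Lambda$. By conservativity and ergodicity, $\Lambda$ is a.e.\ constant. On $E$,
\[
\Lambda=\limsup_{m\to\infty}\frac m{b(\tau_m)} .
\]
It is thus enough to bound this upper limit on sets of positive measure.

Let $\beta=b^{-1}$, and put
\[
I_0(m,t):=\sup_{\lambda>0}\big(m\Phi(\lambda)-\lambda t\big),\qquad\mathcal J(c):=\int_{b(0)}^\infty e^{-I_0(cm,\beta(m))}\frac{\mathrm dm}m .
\]
The function $I_0$ is non-negative, homogeneous of degree one, non-decreasing in $m$ and non-increasing in $t$. We claim that
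\begin{equation}\label{cb}
c(b)=\inf\{c>0:\mathcal J(c)<\infty\}.
\end{equation}
Fix $\theta>1$, and take $\lambda_0$ with $\Phi U\in[1/\theta,\theta]$ on $(0,\lambda_0]$. Both $\Phi$ and $1/U$ are bounded. So there is $D$ such that, for $t\ge Dm$, the values $\lambda>\lambda_0$ play no role and $I(m/\theta,t)\le I_0(m,t)\le I(\theta m,t)$. For $t<Dm$, a small fixed $\lambda$ shows that all three quantities are at least a constant times $m$, because $\Phi(\lambda)/\lambda\to\infty$. This range contributes a finite amount to the integrals. Letting $\theta\downarrow1$ gives \eqref{cb}.

\subsubsection*{The upper bound}
Suppose that $\mathcal J(c)<\infty$, and fix $\theta>1$. For $r=r_\lambda$ we have $P_\lambda r=r-1\le re^{-1/r}$. Hence $\int re^{-\lambda Y}(e^{1/r}h)\circ T_E\le\int rh$ for every $h\ge0$. By induction, for $\lambda\le1$,
\begin{equation}\label{super}
\int r\exp\Big(-\lambda\tau_m+\sum_{i=1}^m\frac1{r\circ T_E^i}\Big)\dd\mu\le\int r\dd\mu\le\frac{C_0}{\Phi(\lambda)} .
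\end{equation}
By \eqref{abel} there is $\lambda_0\le1$ such that the set $G$ on which $\Phi(\lambda)r_\lambda\in[1/\theta,\theta]$ for all $\lambda\le\lambda_0$ has measure greater than $1/\theta$. By Birkhoff's theorem there are $m_0$ and a set $G'\subset G$ of positive measure on which $\sum_{i=1}^m\UU_G\circ T_E^i\ge m/\theta$ for all $m\ge m_0$. For such $m$ and $\lambda\le\lambda_0$, \eqref{super} gives
\[
\mu(G'\cap\{\tau_m\le t\})\le C_0\theta\exp\big(\lambda t-\theta^{-2}m\Phi(\lambda)\big).
\]
If $t\ge m/\lambda_0$, optimising in $\lambda$ gives the bound $C_0\theta\,e^{-I_0(\theta^{-2}m,t)}$.

Take $m_j=\lceil c\theta^{j+3}\rceil$ and $t_j=\beta(\theta^j)$, for large $j$. For $m\in[\theta^j,\theta^{j+1}]$ we have $I_0(cm,\beta(m))\le I_0(\theta^{-2}m_j,t_j)$. Hence $\sum_je^{-I_0(\theta^{-2}m_j,t_j)}<\infty$. By the Borel--Cantelli lemma, a.e.\ on $G'$ we have $\tau_{m_j}>t_j$ for all large $j$ with $t_j\ge m_j/\lambda_0$. The same holds for the remaining large $j$, since $\tau_m/m\to\infty$. Thus $b(\tau_m)>\theta^j$ for $m_j\le m<m_{j+1}$, and $\Lambda\le c\theta^4$. This proves $\Lambda\le c(b)$.

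\subsubsection*{Two lemmas for the lower bound}
The first lemma treats a single block of returns. It rests on the exponential change of measure used for subordinators by Jain and Pruitt \cite{JP}.

\begin{lemma}\label{lem:block}
For every $\theta>1$ there are $H,\delta>0$ with the following property. If $\ell,t>0$ satisfy $I_0(\ell,t)\le H$, and a random variable $Z\ge0$ satisfies $\sup_{\lambda>0}|\EE e^{-\lambda Z}-e^{-\ell\Phi(\lambda)}|\le\delta$, then
\[
\PP(Z\le\theta t)\ge e^{-\theta H}.
\]
\end{lemma}

\begin{proof}
Put $\Psi=\ell\Phi$ and $s=(\theta-1)H/4$. Let $Z'$ be a compound Poisson variable with Laplace transform $e^{-\Psi}$. The function $\Psi'(\lambda)+s/\lambda$ decreases continuously from $\infty$ to $0$, so it equals $t$ at some $\lambda$. At this point
\[
\Psi-\lambda\Psi'=\Psi-\lambda t+s\le H+s .
\]
Under the law with density $e^{\Psi-\lambda Z'}$, the variable $\lambda Z'$ has mean $\lambda t-s$ and variance
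\[
\ell\int(\lambda Y)^2e^{-\lambda Y}\le2\ell\int\big(1-e^{-\lambda Y}-\lambda Ye^{-\lambda Y}\big)=2(\Psi-\lambda\Psi')\le2(H+s).
\]
Let $H$ be large in terms of $\theta$. By Chebyshev's inequality, this law gives probability at least $1/2$ to the event $\lambda t-2s\le\lambda Z'\le\lambda t$. Returning to the original law, and writing $\rho=e^{-\theta H}$, we get
\[
\PP(Z'\le t)\ge\tfrac12e^{-H-2s}=\tfrac12e^{-(1+\theta)H/2}\ge3\rho .
\]
By Weierstrass' theorem there is a polynomial $q$ with $\UU_{[0,1]}(z)-\rho\le q(e^{-z})\le\UU_{[0,\theta]}(z)$ for $z\ge0$. Let $\delta$ be $\rho$ divided by the sum of the moduli of its coefficients. Then
\[
\PP(Z\le\theta t)\ge\EE q(e^{-Z/t})\ge\EE q(e^{-Z'/t})-\rho\ge\PP(Z'\le t)-2\rho\ge\rho .\qedhere
\]
\end{proof}

The second lemma takes the place of the Borel--Cantelli lemma for mixing sequences. It holds for every non-negative function over an ergodic probability-preserving map.

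\begin{lemma}\label{lem:BC}
Let $G\subset E$ have positive measure, and let $K\in\N$ and $0<\rho<1$. Call $(w,t)\in\N\times(0,\infty)$ \emph{admissible} if
\[
P^\ell\UU_{\{\tau_\ell\le t\}}\ge\rho\quad\text{a.e.\ on }G,\qquad\text{where }\ell=(K+1)w .
\]
Suppose that for infinitely many $p\in\N$ we are given a finite family $\mathcal W_p$ of at least $p^6\rho^{-p}$ admissible pairs, in which any two first coordinates differ by a factor at least $2$. Then, for all large such $p$,
\[
\mu\big(\tau_{pKw}\le pt\ \text{ for some }(w,t)\in\mathcal W_p\big)\ge\rho/2 .
\]
\end{lemma}

\begin{proof}
\emph{Step 1: choice of scales.} We use a square function estimate of the standard spectral kind, compare \cite{JOR}. Let $\varsigma$ be the spectral measure of $\UU_G$ on the unit circle, and put
\[
v(w):=\int\min\Big\{w^2|z-1|^2,\ \frac{16}{w^2|z-1|^2}\Big\}\dd\varsigma(z).
\]
Summing two geometric series under the integral shows that the sum of $v(w)$ over $\mathcal W_p$ is at most $32/3<11$. For $n\le pKw$ we have
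\begin{equation}\label{square}
\big\|\Av_w\UU_G\circ T_E^n-\Av_w\UU_G\big\|_2^2=\int|z^n-1|^2\Big|\frac1w\sum_{i<w}z^i\Big|^2\dd\varsigma\le(pK)^2v(w).
\end{equation}

Let $Q=\lceil\rho^{-p}\rceil$. List $\mathcal W_p$ by increasing $w$ and keep every $p$-th pair. For large $p$, the pairs kept contain $p^4$ disjoint groups of $Q$ pairs. One of these groups, $(w_1,t_1),\dots,(w_Q,t_Q)$, listed by decreasing $w$, satisfies
\begin{equation}\label{scales}
w_q\ge(p+1)w_{q+1},\qquad w_Q\ge2^{p-1},\qquad\sum_{q=1}^Qv(w_q)\le11p^{-4}.
\end{equation}

For $1\le q\le Q$ and $1\le k\le p$, consider the window of integers $W_{q,k}=[kKw_q,\,kKw_q+w_q)$. Call it \emph{empty} for $x$ if $T_E^ix\notin G$ for all $i\in W_{q,k}$. This means that $\Av_{w_q}\UU_G(T_E^{kKw_q}x)=0$. By \eqref{square}, \eqref{scales} and Chebyshev's inequality,
\begin{equation}\label{empty}
\mu(\text{some window is empty})\le\mu\Big(\inf_{w\ge2^{p-1}}\Av_w\UU_G<\tfrac12\mu(G)\Big)+\frac{44K^2}{\mu(G)^2\,p}.
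\end{equation}
By Birkhoff's theorem the right side tends to zero as $p\to\infty$.

\emph{Step 2: reading the orbit backwards.} The $\sigma$-fields $\FF_i=T_E^{-i}(\BB|_E)$ decrease. A \emph{backward stopping time} is a bounded function $\sigma$ with values in $\N\cup\{0\}$ such that $\{\sigma=i\}\in\FF_i$ for all $i$. Let $\FF_\sigma$ consist of the sets $A$ with $A\cap\{\sigma=i\}\in\FF_i$ for all $i$. Then $\sigma\ge\sigma'$ implies $\FF_\sigma\subset\FF_{\sigma'}$. For an admissible pair $(w,t)$ and $\ell=(K+1)w$,
\begin{equation}\label{cond}
\mu\big(\tau_\sigma-\tau_{(\sigma-\ell)^+}\le t\ \big|\ \FF_\sigma\big)\ge\rho\quad\text{a.e.\ on }\{x:T_E^{\sigma(x)}x\in G\}.
\end{equation}
Indeed, on $\{\sigma=i\}$, with $n=\min\{i,\ell\}$, the left side is $(P^n\UU_{\{\tau_n\le t\}})\circ T_E^i$, and
\[
P^n\UU_{\{\tau_n\le t\}}=P^\ell\UU_{\{\tau_n\circ T_E^{\ell-n}\le t\}}\ge P^\ell\UU_{\{\tau_\ell\le t\}} .
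\]

Let $\sigma_{q,k}(x)$ be the largest $i\in W_{q,k}$ with $T_E^ix\in G$, or $kKw_q$ if the window is empty. Put $\sigma_{q,0}=0$. These are backward stopping times, and
\[
0<\sigma_{q,k}-\sigma_{q,k-1}\le(K+1)w_q,\qquad\sigma_{q,1}\ge Kw_q\ge\sigma_{q+1,p} .
\]
Define
\[
\Omega_{q,k}:=\{W_{q,k}\text{ is empty}\}\cup\{\tau_{\sigma_{q,k}}-\tau_{\sigma_{q,k-1}}\le t_q\}\in\FF_{\sigma_{q,k-1}} .
\]
The window is empty exactly when $T_E^{\sigma_{q,k}}x\notin G$. So \eqref{cond} gives $\mu(\Omega_{q,k}\mid\FF_{\sigma_{q,k}})\ge\rho$ a.e.\ on the whole of $E$.

The event $\Omega_q:=\bigcap_{k=2}^p\Omega_{q,k}$ belongs to $\FF_{\sigma_{q,1}}$, and successive conditioning gives $\mu(\Omega_q\mid\FF_{\sigma_{q,p}})\ge\rho^p$. Since $\Omega_1,\dots,\Omega_{q-1}\in\FF_{\sigma_{q,p}}$,
\[
\mu\Big(\bigcup_q\Omega_q\Big)\ge1-(1-\rho^p)^Q\ge1-e^{-1}.
\]
The sets $\Omega_q\setminus\bigcup_{q'<q}\Omega_{q'}$ are disjoint, and the $q$-th lies in $\FF_{\sigma_{q,1}}$. Conditioning once more,
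\[
\mu\Big(\bigcup_q(\Omega_q\cap\Omega_{q,1})\Big)\ge\rho(1-e^{-1}).
\]
On $\Omega_q\cap\Omega_{q,1}$, if no window is empty, then $\tau_{pKw_q}\le\tau_{\sigma_{q,p}}\le pt_q$. The lemma follows from \eqref{empty}.
\end{proof}

\subsubsection*{The lower bound}
Suppose that $\mathcal J(c)=\infty$. Fix $\theta>1$ and $K\in\N$, take $H$ and $\delta$ from Lemma \ref{lem:block}, and put $\rho=e^{-\theta H}$. By Lemma \ref{lem:quenched} there are $\ell_0$ and a set $G$ of positive measure on which $\sup_\lambda|P_\lambda^\ell1-e^{-\ell\Phi(\lambda)}|\le\delta$ for all $\ell\ge\ell_0$.

Let $\nu_p$ be the measure, with respect to $\mathrm dm/m$, of the set
\[
\mathcal N_p:=\{m>b(0):I_0(cm,\beta(m))\le\theta^3Hp\}.
\]
Since $\infty=\mathcal J(c)\le\sum_{p\ge0}\nu_{p+1}e^{-\theta^3Hp}$, we have $\nu_p>e^{\theta^2Hp}$ for infinitely many $p$. For large such $p$, the set $\mathcal N_p\cap[e^p,\infty)$ contains $\lceil p^6\rho^{-p}\rceil$ points whose mutual ratios are at least $4$. To each of these points $m$ we associate
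\[
w=\Big\lfloor\frac{cm}{\theta^3p(K+1)}\Big\rfloor,\qquad t=\frac{\beta(m)}p .
\]
For large $p$, these values of $w$ differ by factors at least $2$, and $\ell=(K+1)w\ge\ell_0$. By homogeneity,
\[
I_0(\ell,t/\theta^3)\le\frac{I_0(cm,\beta(m))}{\theta^3p}\le H .
\]
Lemma \ref{lem:block}, applied to the conditional law of $\tau_\ell$ at a point of $G$, shows that $(w,t)$ is admissible.

By Lemma \ref{lem:BC} and Fatou's lemma, the following holds on a set of measure at least $\rho/2$. For infinitely many $p$, one of the chosen points $m\ge e^p$ satisfies $\tau_{pKw}\le\beta(m)$, that is, $b(\tau_{pKw})\le m$. Since $pKw/m\to cK/(\theta^3(K+1))$, this limit is a lower bound for $\Lambda$. Letting $K\to\infty$ and $\theta\downarrow1$ gives $\Lambda\ge c$. Hence $\Lambda\ge c(b)$, and Theorem \ref{thm:test} is proved. \qed

\subsection{Proof of Theorem \ref{thm:lil}}

For large $t$ write $L=L(t)$ and put
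\[
b(t):=\inf_{\lambda>0}\frac{\lambda t+L}{\Phi(\lambda)} .
\]
As a function of $(t,L)\in(0,\infty)^2$, the infimum is positive, concave, non-decreasing and homogeneous of degree one. So $b$ is continuous and strictly increasing, and we extend it to $[0,\infty)$ as in Theorem \ref{thm:test}.

Both $b(t)$ and $B(t)$ are $o(t)$, because $L=o(t)$ and $\lambda/\Phi(\lambda)\to0$. For fixed $\lambda_0>0$, the terms with $\lambda\ge\lambda_0$ in either infimum are at least a constant times $t$. Hence only small $\lambda$ matter, and $B\sim b$ by Lemma \ref{lem:basic}(iii). The same argument shows that replacing $a$ by an asymptotically equivalent function does not change $B$ asymptotically.

Concavity gives $\Phi(\lambda)\le\max\{1,\lambda t\}\Phi(1/t)$. Therefore $1\le b(t)\Phi(1/t)\le1+L$ for large $t$, and so $\log\log b(t)\sim L$ by Lemma \ref{lem:basic}(iii).

For $h>0$, the inequality $I_0(m,t)\le h$ is equivalent to $m\le\inf_\lambda(\lambda t+h)/\Phi(\lambda)$. If $c<1$, this gives $I_0(cb(t),t)\le cL\le\log\log b(t)$ for large $t$, so $\mathcal J(c)=\infty$. If $c>c'>1$, it gives $I_0(cb(t),t)>c'L$, so $\mathcal J(c)<\infty$. By \eqref{cb} we have $c(b)=1$, and \eqref{LIL} follows.

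Now let $a$ be regularly varying with index $\alpha$, and set $\phi_t(s)=\Phi(sL/t)/\Phi(L/t)$. Substituting $\lambda=sL/t$ gives
\[
b(t)=\frac L{\Phi(L/t)}\Big(\sup_{s>0}\frac{\phi_t(s)}{1+s}\Big)^{-1}.
\]
Here $1/\Phi(L/t)\sim\Gamma(1+\alpha)a(t/L)$, and $\phi_t(s)\to s^\alpha$ locally uniformly on $(0,\infty)$. Since $\phi_t$ increases and $\phi_t(s)/s$ decreases, the supremum is at most $1+\delta$ times the supremum over $[\delta,1/\delta]$, for any $\delta\in(0,1)$. It therefore tends to $\sup_ss^\alpha/(1+s)=\alpha^\alpha(1-\alpha)^{1-\alpha}$. This proves \eqref{Brv}. \qed

\subsection{Proof of Theorem \ref{thm:examples}}\label{sub:examples}

Both examples are renewal processes with delays prescribed by an odometer. Let $\xi=(\xi_i)_{i\ge0}$ be independent $\N$-valued variables with $\EE z^{\xi_i}=1-\sqrt{1-z}$. Let $\omega=\sum_i\omega_i2^i$ be an independent Haar-distributed dyadic integer, and let $v(\omega)$ be its $2$-adic valuation. On the probability space $E$ of pairs $(\xi,\omega)$, let $T_E$ shift $\xi$ and add $1$ to $\omega$. This map is ergodic.

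Given a function $\eta(\omega)$ with values in $\N\cup\{0\}$, let $T$ be the Kakutani tower over $T_E$ with height $\xi_0+\eta(\omega)$. It is conservative and ergodic, and its measure is infinite. With $\eta_m(\omega)=\sum_{i=1}^m\eta(\omega-i)$, we have on the base $E$
\begin{equation}\label{renewal}
\sum_{k<n}\widehat T^k\UU_E(\xi,\omega)=\sum_{m\ge0}\PP\big(\xi_1+\dots+\xi_m<n-\eta_m(\omega)\big),
\end{equation}
where $\omega$ is fixed on the right. For $\eta=0$ this is the renewal function $a_n$. Its increments have generating function $(1-z)^{-1/2}$, so $a_n\sim2\sqrt{n/\pi}$.

In general \eqref{renewal} is at most $a_n$. For $D\ge1$, Chernoff's bound shows that the terms of $a_n$ with $m>D\sqrt n$ add up to $O(e^{-D/2}\sqrt n)$. So \eqref{renewal} is at least $a_{\lfloor(1-\eps)n\rfloor}-O(e^{-D/2}\sqrt n)$ whenever $\eta_{\lfloor D\sqrt n\rfloor}\le\eps n$. Off the base, $\widehat T$ evaluates a function one level lower. With Hurewicz's theorem we conclude that:
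\begin{itemize}
\item $T$ is pointwise dual ergodic if $\eta_m/m^2\to0$ a.e.;
\item $T$ is weakly pointwise dual ergodic if $\eta_m/m^2\to0$ in measure.
\end{itemize}

For a positive sequence $c_j\uparrow\infty$, let $\eta'(\omega)=\lfloor4^{v(\omega)}/c_{v(\omega)}\rfloor$ and $v_m=\max_{1\le i\le m}v(\omega-i)$. Among $m$ consecutive dyadic integers, at most $2m2^{-j}$ have valuation $j\le\log_2m$, and at most one has a larger valuation. Hence
\begin{equation}\label{eta}
\eta'_m\le o(m^2)+4^{v_m}/c_{v_m},\qquad\mu(v_m\ge j)\le m2^{-j},\qquad v_m\to\infty .
\end{equation}
In particular, $\eta'_m/m^2\to0$ in measure.

\smallskip
(i) Take $\eta=\eta'$ with $c_j=(j+1)^5$. By \eqref{eta} and the Borel--Cantelli lemma, a.e.\ we have $v_{\lfloor2^j/j^2\rfloor}<j$ for large $j$. Thus $2^{v_m}\le m\,v_m^2$ for large $m$, and $\eta_m=o(m^2)$ a.e. So $T$ is pointwise dual ergodic.

Suppose that $A$ is a Darling--Kac set. Then there are $n_0$ and $C$ such that, a.e.\ on $A$,
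\begin{equation}\label{DK}
\sum_{k=1}^{n_0}\widehat T^k\UU_A>0,\qquad\sum_{k<n}\widehat T^k\UU_A\le C\sqrt n\quad\text{for all }n .
\end{equation}
Let $A_p$ be the set of points of $A$ whose first $p$ successive return times to $A$ are all at most $n_0$. If $\mu(A_p)>0$, the first inequality gives $\mu(A\cap T^{-k}A_p)>0$ for some $1\le k\le n_0$. This set lies in $A_{p+1}$. Hence $\mu(A_p)>0$ for all $p$.

Fix $h\in\N$, and choose $j$ with $4^j/c_j\ge h$. Among any $2^{j+1}$ consecutive columns visited by an orbit, one has height at least $h$. So every orbit segment of length $p=(2^{j+1}+2)h$ contains $h$ consecutive points of a single column. For a segment starting in $A_p$, at least $\lfloor h/n_0\rfloor$ of these points belong to $A$. At the highest of them, $\sum_{k<h}\widehat T^k\UU_A\ge\lfloor h/n_0\rfloor$. This inequality therefore holds on a subset of $A$ of positive measure. For large $h$ it contradicts \eqref{DK}.

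\smallskip
(ii) Take $c_j=\sqrt{\log(j+2)}$ and $\eta=\eta'+\eta''$, with $\eta''$ defined as follows. Let $j_1=1$, $p_k=kj_k$ and $j_{k+1}=4p_k$. The events
\[
G_k:=\{\omega:\omega_i=0\text{ for }2p_k\le i<2p_k+\log_2k\}
\]
are independent, and $1/(2k)\le\mu(G_k)\le1/k$. Put $\eta''(\omega)=2^{p_k}$ if $v(\omega)=j_k$ and $\omega\in G_k$, and put $\eta''=0$ elsewhere.

Let $4^{p_{k-1}}\le m<4^{p_k}$. The indices below $k$ contribute at most $m^{3/2}$ to $\eta''_m$. The index $k$ contributes only if $\omega-1$ or $\omega-m$ lies in $G_k$, which has probability at most $2/k$. Larger indices contribute only if $v_m\ge4p_k$, which has probability at most $4^{-p_k}$. So $\eta_m/m^2\to0$ in measure, and $T$ is weakly pointwise dual ergodic.

Let $\tau_m$ be the time of the $m$-th return to $E$. For $m\ge2$, one of the first $m$ columns has valuation $j=\lfloor\log_2m\rfloor-1$. Hence
\begin{equation}\label{ceiling}
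\tau_m\ge m^2/(16c_j).
\end{equation}
It follows that $S_N\UU_E=O(\sqrt N(\log\log N)^{1/4})$, whereas $B(N)\sim2\sqrt{N\log\log N}$.

By the two Borel--Cantelli lemmas, for a.e.\ $\omega$ there are infinitely many $k$ such that $\omega+i\in G_k$ for all $0\le i<2^{j_k+1}$. For such $k$, one of the first $2^{j_k+1}$ columns has height greater than $N=2^{p_k}$. By \eqref{ceiling} and $\log j_k=O(k\log k)$,
\[
\sum_{n=1}^N\frac{\UU_E\circ T^n}{a_n}\le\sum_{m=1}^{2^{j_k+1}}\frac1{a_{\tau_m}}=O\big(j_k(\log j_k)^{1/4}\big)=o(p_k)=o(\log a_N).
\]
This proves (ii) on $E$. It follows on $X$, since every orbit enters $E$. \qed

\section{Proofs of the theorems for the applications}\label{sec:appl}

\subsection{Proof for the continued fraction algorithms}

We use the following facts from \cite[Sections 3 and 5]{BS2}. The digits $d_j$ and $2h_j$ are the successive values of an observable $g$ along the orbits of an interval map, with these data:
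\[
\begin{array}{l|c|c|c|c}
&g(x)&\text{invariant density}&E&\mu(\varphi_E>n)\\ \hline
\text{backward}&\lfloor\frac1{1-x}\rfloor+1&\frac1{x\log2}&[\frac12,1]&\sim\frac1{n\log2}\\[4pt]
\text{even-integer}&2\lfloor\frac1{2x}+\frac12\rfloor&\frac2{(1-x^2)\log3}&[0,\frac12]&\sim\frac1{n\log3}
\end{array}
\]
In both cases $\mu(E)=1$ and $g=2$ outside $E$. The map $T_E$ is expanding, with full branches and bounded distortion, and is therefore continued fraction mixing \cite[Chapter 4]{Aa}. The functions $\varphi_E$ and $Y=g+2(\varphi_E-1)$ are constant on its branches.

By \cite[Lemma 3.7.4]{Aa}, $E$ is a Darling--Kac set for the Kakutani towers over $T_E$ with heights $\varphi_E$ and $Y$. On the base, the dual sums of such a tower are those in \eqref{induced}. By Hurewicz's theorem, $(T,1)$ and $(T,g)$ are pointwise dual ergodic.

Integrating the densities gives $\mu(g>n)\sim1/(n\log2)$ in the first case and $\mu(g>n)\sim2/(n\log3)$ in the second. Thus $\mu(g>n)\sim\kappa\,\mu(\varphi_E>n)$, with $\kappa=1$ and $\kappa=2$ respectively. Consequently
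\[
\int_E\min\{Y,n\}\dd\mu\sim(\kappa+2)\int_E\min\{\varphi_E,n\}\dd\mu ,
\]
and both sides are asymptotic to a multiple of $\log n$. When the truncated mean of the height is slowly varying, the return sequence is asymptotic to $n$ divided by this mean \cite[Proposition 3.8.7]{Aa}. Corollary \ref{cor:density} applies with $\gamma=\kappa+2$, and Theorem \ref{thm:cf} follows. \qed

\subsection{Proof for geodesic flows}

We construct a pointwise dual ergodic map which has a common conservative ergodic extension with the time $-\log 2$ map of the flow.

\emph{Step 1: distribution of an orbit of $\Gamma$.} A ball of radius $t$ contains $O(e^{dt})$ points of $\Gamma o$. Hence the function \eqref{poincare} satisfies
\begin{equation}\label{incr}
a(t+1)-a(t)=O(1).
\end{equation}
As in Patterson's construction, consider the probability measures
\[
\nu_t:=\frac{c_d}{a(t)}\sum_{\dist(o,\gamma o)\le t}e^{-d\dist(o,\gamma o)}\delta_{\gamma o}.
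\]
Since $a(t)\to\infty$, every weak limit is carried by the sphere at infinity. By \eqref{incr}, moving the centre of the ball of summation changes $\nu_t$ by $O(1/a(t))$. So every weak limit is a $\Gamma$-conformal measure of dimension $d$. When the Poincar\'e series diverges at $d$, there is only one such probability measure \cite{Su,Ni}. Therefore $\nu_t$ converges to the visual measure seen from $o$.

\emph{Step 2: a Markov operator on frames.} Use the half-space model, with points $z=(u,y)\in\R^d\times(0,\infty)$. Identify the oriented frame bundle of $\mathcal M$ with $\Gamma\backslash\mathcal G$, where $\mathcal G=\operatorname{Isom}^+(\mathbb H^{d+1})$. We also write $\mathsf m$ for its Haar measure, normalised to project to the volume. Let $n_u$ be horizontal translation by $u$, and let $D(z)=z/2$. With a reference frame pointing downwards at $(0,1)$, the map $x\mapsto xD$ is the frame flow at time $\log2$. For $\eps\in\{0,1\}^d$ put $s_\eps=n_{\eps/2}D$, and define
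\[
\mathcal Ph(x):=2^{-d}\sum_\eps h(xs_\eps).
\]

Let $\psi\ge0$ be the lift to $\mathbb H^{d+1}$ of a continuous function of integral $1$ on $\mathcal M$ which is radial about $\Gamma o$ and supported in a small embedded ball. With $W=[0,1)^d\times(1/2,1]$, set
\[
h(\Gamma q):=\int_W\psi(qz)\,y^d\dd\mathrm{vol}(z),\qquad q\in\mathcal G .
\]
Since $y^d\dd\mathrm{vol}=\mathrm du\dd y/y$, we have $\int h\dd\mathsf m=\log2$. The boxes $s_{\eps_1}\cdots s_{\eps_k}W$ tile $[0,1)^d\times(2^{-k-1},2^{-k}]$, so
\begin{equation}\label{boxes}
\sum_{k<n}\mathcal P^kh(\Gamma q)=\int_{[0,1)^d\times(2^{-n},1]}\psi(qz)\,y^d\dd\mathrm{vol}(z).
\end{equation}

Fix $q$. The function $\psi\circ q$ is a sum of radial bumps centred at the points $z_\gamma=q^{-1}\gamma o$. As $y^d$ is harmonic, the integral of one bump against $y^d\dd\mathrm{vol}$ is $y(z_\gamma)^d$. Let $z_0=q^{-1}o=(u_0,y_0)$ and $k(u)=y_0/(|u-u_0|^2+y_0^2)$. The visual measure from $z_0$ is $c_dk(u)^d\dd u$. Moreover $e^{-\dist(z_0,z)}\sim y\,k(u)$ as $y\to0$, locally uniformly in $u$. By Step 1,
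\[
\frac1{a(t)}\sum_{\dist(z_0,z_\gamma)\le t}y(z_\gamma)^d\,\delta_{z_\gamma}\longrightarrow\mathrm du
\]
vaguely on the closed half-space. The bumps shrink to points near $y=0$, and the boundary of the unit cube is Lebesgue null. By \eqref{incr}, replacing the cut-off $y>2^{-n}$ in \eqref{boxes} by $\dist(z_0,z_\gamma)\le n\log2$ causes a bounded error. Hence, at every frame,
\begin{equation}\label{geopde}
\sum_{k<n}\mathcal P^kh\sim a(n\log2)=a_n\int h\dd\mathsf m,\qquad a_n:=\frac{a(n\log2)}{\log2}.
\end{equation}

\emph{Step 3: the transformation.} Give $\Omega=(\{0,1\}^d)^{\N}$ the uniform product measure. On $\Gamma\backslash\mathcal G\times\Omega$ define
\[
T(x,\eps_1,\eps_2,\dots)=(xs_{\eps_1}^{-1},\eps_2,\eps_3,\dots).
\]
This map preserves the product measure, and $\widehat T=\mathcal P$ on functions of $x$. Since $Dn_u=n_{u/2}D$, the substitution $x=x'n_u^{-1}$ exhibits $T$ as a factor of
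\[
\widetilde T(x',u,\eps_1,\eps_2,\dots)=\big(x'D^{-1},(u+\eps_1)/2,\eps_2,\eps_3,\dots\big),\qquad u\in[0,1)^d .
\]
The map $\widetilde T$ is the product of $x'\mapsto x'D^{-1}$ with a two-sided Bernoulli shift.

The first factor is conservative, because the geodesic flow is conservative and the fibres of the frame bundle are compact. By the Hopf argument for conservative maps \cite{Co}, its invariant sets are invariant modulo null sets under both horospherical subgroups. These generate $\mathcal G$, so it is ergodic. The product of a conservative ergodic transformation with a mixing probability-preserving one is conservative and ergodic, see \cite{FW} and \cite[\S2.7]{Aa}. Thus $\widetilde T$ and $T$ are conservative and ergodic. By \eqref{geopde} and Hurewicz's theorem, $T$ is pointwise dual ergodic with return sequence $(a_n)$.

Theorems \ref{thm:second} and \ref{thm:lil} now apply to $T$ with $g\equiv1$. The normalisation in \eqref{LIL} is asymptotic to $B(N\log2)/\log2$. By Hopf's theorem for $\widetilde T$, together with partial summation in the case of \eqref{CE}, both conclusions hold for every non-negative integrable function on the extension. We apply them to the lift of $\int_0^{\log2}f\circ\mathsf g_{-s}\dd s$, whose integral is $\log2\int f\dd\mathsf m$. In view of \eqref{incr}, this gives Theorem \ref{thm:geo} for the reversed flow. The involution $v\mapsto-v$ reverses the flow and preserves $\mathsf m$, which completes the proof. \qed

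\end{document}
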